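\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\tcG}{\widetilde{\mathcal G}}
\newcommand{\cO}{\mathcal O}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Sandon-type metrics without periodic Reeb flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fraser, Polterovich and Rosen associated a stably unbounded conjugation-invariant norm to every closed orderable contact manifold with a periodic Reeb flow. We extend their norm to all closed orderable manifolds. Using Dehn twists, we prove that it dominates $k$ independent monotone quasi-morphisms on a large class of manifolds, which includes the connected sum of any Liouville fillable manifold with $k$ copies of $ST^*S^n$. In every dimension $2n-1\geq 3$ this gives examples with no positive loops, and quasi-morphisms on the contactomorphism group itself. In the other direction, orderability alone does not suffice: for the cosphere bundle of a product, such as the $3$-torus, every conjugation-invariant norm compatible with the order is bounded.
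\end{abstract}

\section{Introduction}

A function $\nu\colon G\to[0,\infty)$ on a group is a \emph{conjugation-invariant norm} if it vanishes exactly at the identity, is symmetric and subadditive, and is constant on conjugacy classes. It is \emph{stably unbounded} if $\nu(g^N)\geq c|N|$ for some $g\in G$, some $c>0$ and all $N\in\Z$.

We study such norms on the identity component $\cG=\cG(V)$ of the contactomorphism group of a closed contact manifold $V$, and on its universal cover $\tcG$. Non-negative contact Hamiltonians define a relation $\preceq$ on $\tcG$, and $V$ is \emph{orderable} if this is a partial order \cite{EP}. We call a norm \emph{monotone} if $\id\preceq f\preceq g$ implies $\nu(f)\leq\nu(g)$.

The subject began with Sandon's norm for $\R^{2n}\times S^1$ \cite{San}. For closed manifolds, the group $\tcG$ is known to have:
\begin{itemize}
\item a stably unbounded monotone norm, if $V$ is orderable and has a periodic Reeb flow (Fraser, Polterovich and Rosen \cite{FPR}; see \cite{CS} for projective spaces);
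\item non-zero homogeneous quasi-morphisms, if $V$ is a projective space \cite{Giv}, a lens space \cite{GKPS}, or one of the prequantizations in \cite{BZ,Zap};
\item only bounded norms, if $V$ is a standard sphere \cite{FPR} or has a supporting open book with flexible pages \cite{CM}.
\end{itemize}
All manifolds in the first two items have periodic Reeb flows. Without periodicity one still has the oscillation norm of Colin and Sandon \cite{CS}, which is monotone, but we know of no such case where it was shown to be unbounded. The spectral invariants of \cite{AA,CKZ} need no periodicity, but they are not conjugation-invariant. Cant, Kilgore and Zhang \cite{CKZ} also construct a monotone Givental-type index for certain quotient manifolds; its stated properties do not include the quasi-morphism inequality.

This paper examines the periodicity hypothesis from both sides. In Section~\ref{sec:constr} we extend the norm $\nu$ of \cite{FPR} to all closed orderable manifolds. Up to a constant factor, it is the largest monotone norm. We then attach a monotone quasi-morphism to a Lagrangian sphere in a Liouville filling, given a Lagrangian disc that meets it once. The main result, Theorem~\ref{thm:main}, has the following consequences for all $n\geq2$ and $k\geq1$.
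\begin{itemize}
\item Let $V$ be the connected sum of any Liouville fillable $(2n-1)$-manifold with $k$ copies of $ST^*S^n$. Then $\tcG(V)$ has $k$ independent monotone quasi-morphisms, and $(\tcG(V),\nu)$ admits a quasi-isometric monomorphism of $\R^k$. Some of these manifolds have no positive loop of contactomorphisms at all.
\item If the filling has $2c_1=0$, then $k-1$ independent combinations of these quasi-morphisms descend to $\cG(V)$. We know of no earlier non-zero homogeneous quasi-morphism on $\cG(V)$ for a closed $V$. It was asked in \cite{FPR} whether all conjugation-invariant norms on $\cG(V)$ are bounded when $\dim V=3$. The manifold $\R P^3\#\R P^3$ shows that they are not.
\item For even $n\geq4$, such quasi-morphisms exist for suitable contact structures on the sphere $S^{2n-1}$.
\end{itemize}

One might hope to delete periodicity from the theorem of \cite{FPR} altogether. Section~\ref{sec:obstr} shows that this is impossible. The cosphere bundle of a product $M_1\times M_2$ is orderable, yet all its monotone norms, including the oscillation norm, are bounded. Thus $\nu$ is bounded for $\T^3$ and stably unbounded for $\T^3\#\R P^3$. Whether $\tcG(\T^3)$ has an unbounded non-monotone norm remains open.

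Our construction follows the scheme of \cite{FPR}, with a Dehn twist in the role of the central Reeb loop. The use of duality to turn a subadditive function into a quasi-morphism is due to Entov and Polterovich \cite{EnP}. Floer ranks under iterated twists were studied by Keating \cite{Ke}, and Floer theory was applied to positive Legendrian isotopies in \cite{CCD}. The boundedness proof adapts Sikorav's shortening trick \cite{Sik}, in the algebraic form of \cite{BIP}.

\section{Constructions}\label{sec:constr}

\subsection{Preliminaries}

All contact manifolds are closed, connected and co-oriented, of dimension $2n-1\geq3$. Fix a contact form on $V$. Contact Hamiltonians are $\R_+$-equivariant functions on the symplectization $SV=V\times\R_+$. The coordinate $s\in\R_+$ generates the Reeb flow $e^t\in\tcG$, and we put $e=e^1$.

We use the following facts from \cite{EP} and \cite[Section 2.1]{FPR}. The relation $\preceq$ is reflexive, transitive and bi-invariant. If $F_t\leq G_t$, then the elements they generate satisfy $f\preceq g$. Write $f\succ\id$ if $f$ is generated by a positive Hamiltonian, or equivalently if $f\succeq e^\eps$ for some $\eps>0$. Such an $f$ is \emph{dominant}: every element is $\preceq f^N$ for large $N$. A \emph{positive loop} is an element $\gamma\succ\id$ of the central subgroup $\pi_1(\cG)\subset\tcG$. The manifold $V$ is orderable if and only if $\id$ is not a positive loop.

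A \emph{quasi-morphism} is a real function $\mu$ on a group whose \emph{defect} $\sup|\mu(fg)-\mu(f)-\mu(g)|$ is finite. It is \emph{homogeneous} if $\mu(f^N)=N\mu(f)$ for all $N\in\Z$. In that case it is conjugation-invariant, and additive on commuting elements. It is \emph{monotone} if $f\preceq g$ implies $\mu(f)\leq\mu(g)$.

\subsection{The norm $\nu$}

For $f\in\tcG$ let $\nu_+(f)$ be the least $k\geq0$ such that $f\preceq c_1\cdots c_k$ for some conjugates $c_1,\dots,c_k$ of $e$. It is finite because $e$ is dominant. Put
$$\nu(f)=\max\bigl(\nu_+(f),\nu_+(f^{-1})\bigr).$$
If the Reeb flow is $1$-periodic, then $e$ is central and $\nu(f)=\min\{k\geq 0: e^{-k}\preceq f\preceq e^k\}$. This is the norm of \cite{FPR}.

\begin{prop}\label{prop:nu}
\begin{enumerate}
\item If $V$ is orderable, $\nu$ is a monotone conjugation-invariant norm. It is stably unbounded if, in addition, $V$ has a positive loop.
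\item Every monotone conjugation-invariant norm $\rho$ satisfies $\rho\leq3\rho(e)\,\nu$.
\item If $\mu$ is a monotone homogeneous quasi-morphism of defect $\delta$, then $|\mu|\leq(\mu(e)+\delta)\,\nu$. If $\mu\neq0$, then $V$ is orderable.
\end{enumerate}
\end{prop}

\begin{proof}
By bi-invariance of $\preceq$, the function $\nu_+$ is subadditive, conjugation-invariant and non-decreasing. Also, $\nu(f)=0$ means $\id\preceq f\preceq\id$. This gives the first claim in (1). If $\gamma$ is a positive loop, then $e\preceq\gamma^a$ for some $a\geq1$. Since $\gamma$ is central, a product of $k$ conjugates of $e$ is $\preceq\gamma^{ak}$. Orderability then gives $\nu(\gamma^N)\geq|N|/a$.

For (2), write $f\preceq g$ and $f^{-1}\preceq h$, where $g$ and $h$ are products of at most $\nu(f)$ conjugates of $e$. Then $\id\preceq hf\preceq hg$, so $\rho(f)\leq\rho(h)+\rho(hg)\leq3\rho(e)\nu(f)$.

The inequality in (3) follows by applying $\mu$ to $f\preceq g$ and $f^{-1}\preceq h$. If $V$ is not orderable, then $\id$ is dominant. Hence $\mu\leq0$ everywhere, and so $\mu=0$.
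\end{proof}

We now describe the manifolds to which our construction applies. Let $D=\{|p|\leq1\}\subset T^*S^n$, where $S^n$ is the unit sphere. Let $P\subset\partial D=ST^*S^n$ be the union of the orbits of the geodesic flow through one fixed fiber. It is an embedded copy of $S^{n-1}\times S^1$.

\begin{defin}
A Liouville domain $W$ with connected boundary \emph{has $k$ free spheres} if it is obtained from $W'\sqcup D_1\sqcup\dots\sqcup D_k$ by successively attaching Weinstein handles away from $P_1\cup\dots\cup P_k$. Here $W'$ is any Liouville domain, possibly empty, and each $(D_j,P_j)$ is a copy of $(D,P)$.
\end{defin}

\begin{thm}\label{thm:main}
Let $W$ have $k\geq1$ free spheres, and let $V=\partial W$.
\begin{enumerate}
\item There are monotone homogeneous quasi-morphisms $\mu_1,\dots,\mu_k$ on $\tcG(V)$ and a homomorphism $\Psi\colon\R^k\to\tcG(V)$ with $\mu_j(\Psi(t))=t_j$. In particular $V$ is orderable, $\nu$ is stably unbounded, and $\Psi$ is a quasi-isometric monomorphism.
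\item If $2c_1(W)=0$, then all the $\mu_j$ agree on $\pi_1(\cG)$. Hence the differences $\mu_j-\mu_k$, $j<k$, descend to linearly independent homogeneous quasi-morphisms on $\cG(V)$. The norm $\nu_*$ on $\cG(V)$, defined as the minimum of $\nu$ over all lifts, admits a quasi-isometric monomorphism of $\R^{k-1}$.
\end{enumerate}
\end{thm}

Part (1) is proved in Section~\ref{subsec:qm} and part (2) in Section~\ref{subsec:loops}.

\subsection{Floer cohomology and Dehn twists}

Let $W$ be a Liouville domain of dimension $2n\geq4$ with connected boundary $V$. We use the same letter for its completion, whose end is $\{s\geq1\}\subset SV$. A \emph{plane} is a Lagrangian submanifold $K\subset W$ obtained by completing a Lagrangian disc with Legendrian boundary in some $\{s\leq R\}$. We write $\partial K\subset V$ for its boundary at infinity. Planes are exact, and we identify those that differ by a compactly supported Hamiltonian isotopy.

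Two planes are \emph{separated} if their boundaries are disjoint. A closed Lagrangian counts as separated from every plane. By Sard's theorem, $e^t\partial K$ is disjoint from a given Legendrian submanifold for almost every $t$.

Let $Z$ be a parametrized Lagrangian sphere in the interior of the domain, and let $\tau$ be the Dehn twist along $Z$. Every $f\in\tcG$ extends to a Hamiltonian diffeomorphism $\bar f$ of $W$, by cutting off a contact Hamiltonian in the end. This extension is the identity near $Z$ and commutes with $\tau$. It is unique up to compactly supported Hamiltonian isotopy. Thus $\tcG$ acts on planes, and the action commutes with
$$\sigma:=\tau^{-1}.$$

We use Lagrangian Floer cohomology over $\Z/2$, for planes and closed exact Lagrangians. It is ungraded until Section~\ref{subsec:loops}. The required facts are the following.

\begin{itemize}
\item[(F1)] For separated $K,K'$ there is a finite-dimensional space $HF(K,K')$, computed by a complex generated by transverse intersection points. For pairwise separated Lagrangians there are associative products $HF(K',K'')\otimes HF(K,K')\to HF(K,K'')$. The spaces and products are invariant under $\bar f$ and $\tau$, and under isotopies during which the Lagrangians stay separated.
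\item[(F2)] There is a perfect pairing of $HF(K,K')$ with $HF(K',K)$, for which $\langle a,b\cdot c\rangle$ is cyclically symmetric.
\item[(F3)] If $f\succ\id$ and $K,fK$ are separated, there is a continuation element $c\in HF(fK,K)$. Multiplication by $c$ is an isomorphism $HF(Y,fK)\to HF(Y,K)$ for every closed exact Lagrangian $Y$.
\item[(F4)] For separated planes $K,K'$ there is a long exact sequence
$$\cdots\to HF(Z,K')\otimes HF(K,Z)\to HF(K,K')\to HF(K,\tau K')\to\cdots$$
in which the first displayed map is the product.
\end{itemize}

For (F1) and (F3) see \cite[Sections 3.2--3.3]{GPS}. For (F2) see \cite[Sections 8 and 12]{Se08}. Fact (F4) is Seidel's exact sequence \cite{Se03}, \cite[Corollary 17.17]{Se08}.

Seidel's statements concern closed Lagrangians, and ours reduce to them as follows. Take a large domain $\{s\leq R\}$ containing all the intersection points. Attach Weinstein handles along the disjoint boundaries of the planes involved, so that each plane closes up. By the maximum principle \cite[Lemma 7.2]{AS}, holomorphic polygons stay in $\{s\leq R\}$. So the spaces and products do not change.

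A reversal of conventions would exchange $\tau$ and $\tau^{-1}$ in (F4). Our arguments do not depend on this choice.

\subsection{The quasi-morphism}\label{subsec:qm}

\begin{thm}\label{thm:qm}
Suppose that a plane $L$ meets $Z$ transversely in a single point. Then there is a monotone homogeneous quasi-morphism $\mu$ on $\tcG(V)$ such that $\mu(f)=m$ whenever $fL=\sigma^mL$.
\end{thm}

Let $\cO$ be the set of planes $f\sigma^mL$ with $f\in\tcG$ and $m\in\Z$. For $K\in\cO$ the spaces $HF(Z,K)$ and $HF(K,Z)$ are one-dimensional. Denote their generators by $x_K$ and $y_K$. For separated $K,K'\in\cO$ write
$$K<K'\quad\text{if}\quad x_{K'}\cdot y_K\neq0\ \text{ in } HF(K,K').$$
By (F2), this holds if and only if
\begin{equation}\label{eq:ess}
a\cdot x_{K'}=x_K\quad\text{for some } a\in HF(K',K).
\end{equation}
By (F1), the relation is invariant under $\tcG$ and $\sigma$, and under isotopies through separated pairs.

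\begin{lemma}\label{lem:strict}
\begin{enumerate}
\item If $K<K'<K''$ and $K,K''$ are separated, then $K<K''$.
\item If $f\succ\id$ and $K,fK$ are separated, then $K<fK$.
\item For separated $K,K'$, exactly one of the relations $K<K'$ and $K'<\sigma K$ holds.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) follow from \eqref{eq:ess}, using associativity and (F3) respectively. For (3), put
\begin{align*}
a&=\dim HF(K,K')=\dim HF(\tau K',\tau K),\\
b&=\dim HF(K,\tau K')=\dim HF(\tau K',K),
\end{align*}
where we used (F1) and (F2). The first term of (F4) is one-dimensional. So $b=a-1$ if $K<K'$, and $b=a+1$ otherwise. The sequence for the pair $(\tau K',K)$ shows in the same way that $a=b-1$ if and only if $\tau K'<K$. Hence exactly one of $K<K'$ and $\tau K'<K$ holds. The latter is equivalent to $K'<\sigma K$.
\end{proof}

For arbitrary $K,K'\in\cO$, write $K\leq K'$ if $K<fK'$ for every $f\succ\id$ such that $K$ and $fK'$ are separated. This relation is invariant under $\tcG$ and $\sigma$.

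\begin{lemma}\label{lem:order}
\begin{enumerate}
\item The relation $\leq$ is reflexive and transitive, and $f\preceq g$ implies $fK\leq gK$.
\item For separated planes, $K\leq K'$ is equivalent to $K<K'$.
\item For any $K,K'\in\cO$, either $K\leq K'$ or $K'\leq\sigma K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $f\preceq g$ and $h\succ\id$, then $hgf^{-1}\succ\id$. So $fK\leq gK$ by Lemma~\ref{lem:strict}(2), and reflexivity is a special case.

Now let $K\leq K'\leq K''$, and take $f\succ\id$ with $K,fK''$ separated. Choose a small $\eps>0$ such that $e^{-\eps}f\succ\id$ and $e^\eps K'$ is separated from both $K$ and $fK''$. Then $K<e^\eps K'$ and $K'<e^{-\eps}fK''$. Thus $K<e^\eps K'<fK''$, and so $K<fK''$.

(2) By isotopy invariance, $K<K'$ is equivalent to $K<e^\eps K'$ for small $\eps$. So $K\leq K'$ implies $K<K'$. Conversely, let $K<K'$, and take $f\succ\id$ with $K,fK'$ separated. For a small generic $\eps>0$ we have $K<e^\eps K'<fK'$, and so $K<fK'$.

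(3) If $K\not\leq K'$, there is an $f\succ\id$ such that $K,fK'$ are separated and $K\not<fK'$. Then $fK'<\sigma K$ by Lemma~\ref{lem:strict}(3). Hence $K'\leq fK'\leq\sigma K$.
\end{proof}

We need a parallel copy of $L$. Identify $L$ with $\R^n$ so that the Liouville flow is the radial dilation at infinity. Extend a linear coordinate on $L$ to a Hamiltonian on $W$ that is homogeneous at infinity. Its vector field is nowhere tangent to $L$, and the induced contact vector field is nowhere tangent to $\partial L$. Flowing for a short time gives $\phi\in\tcG$ such that $L'=\phi L$ is separated from $L$ and has a representative disjoint from $L$. Thus $HF(L,L')=HF(L',L)=0$, and the two lemmas give
\begin{equation}\label{eq:parallel}
L'\not\leq L,\qquad L'<\sigma L,\qquad L<\sigma L'.
\end{equation}

\begin{lemma}\label{lem:dominant}
We have $\sigma^aL\leq\sigma^bL$ if and only if $a\leq b$. For every $f\in\tcG$ there is an $m\in\Z$ with $fL\leq\sigma^mL$.
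\end{lemma}

\begin{proof}
Let $f\succ\id$ with $L,fL$ separated. If $fL<L$, then $f^NL\leq L$ for all $N\geq1$. Since $f$ is dominant, this gives $L'\leq L$, contrary to \eqref{eq:parallel}. So $L<\sigma fL$ by Lemma~\ref{lem:strict}(3). This proves $L\leq\sigma L$. On the other hand $\sigma L\not\leq L$, since otherwise $L'\leq\sigma L\leq L$. The first claim follows.

By \eqref{eq:parallel} and isotopy invariance, $e^\eps L<\sigma L'<\sigma^2L$ for small $\eps>0$. Since $\sigma$ commutes with $e^\eps$, induction gives $e^{N\eps}L\leq\sigma^{2N}L$. The second claim follows because $e^\eps$ is dominant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qm}]
If $fL\leq\sigma^aL$ and $gL\leq\sigma^bL$, then
$$fgL\leq f\sigma^bL=\sigma^bfL\leq\sigma^{a+b}L.$$
For $g=f^{-1}$ this forces $a+b\geq0$. Therefore
$$\ell(f)=\min\{m\in\Z: fL\leq\sigma^mL\}$$
is finite. It is subadditive and non-decreasing with respect to $\preceq$.

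Let $m=\ell(f)$. Since $fL\not\leq\sigma^{m-1}L$, Lemma~\ref{lem:order}(3) gives
\begin{equation}\label{eq:lower}
\sigma^{\ell(f)-2}L\leq fL.
\end{equation}
Equivalently $f^{-1}L\leq\sigma^{2-m}L$, that is, $\ell(f^{-1})\leq2-\ell(f)$. Combining this with $\ell(g)\leq\ell(f^{-1})+\ell(fg)$, we obtain
$$0\leq\ell(f)+\ell(g)-\ell(fg)\leq2.$$
So $\ell$ is a quasi-morphism. Its homogenization $\mu(f)=\lim_{N\to\infty}\ell(f^N)/N$ is monotone, and differs from $\ell$ by at most $2$. If $fL=\sigma^mL$, then $\ell(f^N)=mN$, and so $\mu(f)=m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Let $Z_j$ be the zero section of $D_j$, and let $L_j$ be the completed cotangent fiber used to define $P_j$. Let $\sigma_j$ and $\mu_j$ be the corresponding inverse twist and quasi-morphism.

Choose a function $\chi_j\geq0$ on $\partial D_j$ that equals $1$ near $P_j$ and vanishes near the attaching regions. The contact Hamiltonian $2\pi\chi_j|p|$ extends by zero to $SV$. Let $g_j^t\in\tcG$ be its flow. These flows have disjoint supports, so they commute, and $g_i^tL_j=L_j$ for $i\neq j$.

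Let $\varphi^t$ be the unit speed cogeodesic flow, which is $2\pi$-periodic. For a function $\beta$ that vanishes near $0$ and is constant at infinity, put
$$L_j^\beta=\{\varphi^{\beta(|p|)}(p):p\in L_j\}.$$
This plane lies in the union of $D_j$ and the cone over $P_j$, which is untouched by the handles. By linear interpolation, its class depends only on $\beta(\infty)$.

Cutting off the Hamiltonian of $g_j^r$ by a function of $|p|$ shows that $g_j^rL_j=L_j^\beta$ with $\beta(\infty)=2\pi r$. The model Dehn twist is $p\mapsto\varphi^{\psi(|p|)}(p)$, where $\psi=\pm\pi$ near $0$ and $\psi=0$ outside $D_j$. Its square therefore also takes $L_j$ to some $L_j^\beta$, with $\beta(\infty)=\mp2\pi$. Hence $g_j^1L_j=\sigma_j^{\pm2}L_j$. Since $g_j^1\succeq\id$ and $\mu_j$ is monotone, the sign is $+$. Thus
\begin{equation}\label{eq:stair}
\sigma_j^{2r}L_j=g_j^rL_j=L_j^\beta\qquad\text{for } r\in\Z,\ \beta(\infty)=2\pi r.
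\end{equation}

It follows that $\mu_j(g_j^t)=2t$ for integer $t$. Homogeneity and monotonicity extend this to all real $t$. Also $\mu_j(g_i^t)=0$ for $i\neq j$. So $\Psi(t)=\prod_jg_j^{t_j/2}$ satisfies $\mu_j(\Psi(t))=t_j$.

Proposition~\ref{prop:nu}(3) shows that $V$ is orderable and that $\nu(\Psi(t))\geq c\|t\|_\infty$ for some $c>0$. The Hamiltonian of $\Psi(t)$ is bounded in absolute value by $C\|t\|_\infty s$, so $\nu(\Psi(t))\leq C\|t\|_\infty+1$.
\end{proof}

\subsection{Loops of contactomorphisms}\label{subsec:loops}

Assume that $2c_1(W)=0$, and trivialize the square of the canonical bundle. Planes and the spheres $Z_j$ can then be graded \cite{Se00}. Floer cohomology becomes $\Z$-graded, with
$$HF^i(K[a],K'[b])=HF^{i+b-a}(K,K').$$
Products and continuation elements have degree zero. Grade the twist $\tau$ trivially outside its support. Then $\tau Z=Z[d]$ with $d=1-n$ \cite{Se00}, and the map $HF(K,K')\to HF(K,\tau K')$ in (F4) preserves degree \cite[Corollary 17.17]{Se08}. We use only that $d$ is non-zero and the same for all spheres.

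For $\gamma\in\pi_1(\cG)$ the extension $\bar\gamma$ has compact support. It inherits a grading from the isotopy that defines it. Since $V$ is connected, $\bar\gamma$ acts at infinity as the shift by a single integer $I(\gamma)$. Clearly $I(\gamma^m)=mI(\gamma)$ for $m\in\Z$.

\begin{prop}\label{prop:loops}
In the setting of Theorem~\ref{thm:main}(2), $\mu_j(\gamma)=I(\gamma)/d$ for every $j$ and every $\gamma\in\pi_1(\cG)$.
\end{prop}

We first record how degrees behave when a modification of a plane is repeated.

\begin{lemma}\label{lem:shell}
Let $N,N'$ be separated graded planes, conical on $\{s\geq R\}$. Let $N_1$ agree with $N$ below a compact shell in $\{s>R\}$, and with $N[u]$ above it. Let $N_r$ be obtained by repeating this modification in $r$ disjoint shells, numbered $a=0,\dots,r-1$ outwards, by means of the Liouville flow.

Then, after a perturbation, the generators of $CF(N',N_r)$ in the $a$-th shell have degrees $\delta-au$, where $\delta$ runs through a finite list independent of $a$ and $r$. The list is unchanged if all shells are pushed outwards by the Liouville flow.
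\end{lemma}

\begin{proof}
Make the intersections in the first shell transverse, and use the same perturbation in every shell. The Liouville flow preserves the ends of $N$ and $N'$. It carries transverse intersection points to transverse intersection points, and their degrees are constant by continuity. In the $a$-th shell, $N_r$ is a rescaled copy of $N_1[au]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:loops}]
We omit the index $j$. Grade $Z$, and grade each $K\in\cO$ so that $x_K$ has degree zero. The extensions $\bar f$ preserve this normalization, and so does $\sigma=\tau^{-1}[d]$. Consequently $\sigma K$ agrees with $K[d]$ at infinity, and $\gamma K$ agrees with $K[I(\gamma)]$ at infinity. The map in (F4) becomes
\begin{equation}\label{eq:map}
HF^i(K,K')\to HF^{i+d}(K,\sigma^{-1}K').
\end{equation}
By exactness and Lemma~\ref{lem:strict}(3), it is injective whenever $\sigma^{-1}K'<K$.

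Fix $m\geq1$. Put $K=\gamma^mL'=\gamma^m\phi L$ and $b=\ell(\gamma^m\phi)-2$. The plane $K$ is separated from all the planes $\sigma^iL$. By \eqref{eq:lower} we have $\sigma^iL<K$ for all $i\leq b$. In particular, \eqref{eq:ess} gives $HF^0(K,\sigma^bL)\neq0$. Applying the injective maps \eqref{eq:map} $b+2r$ times, we find
\begin{equation}\label{eq:nonzero}
HF^{(b+2r)d}(K,\sigma^{-2r}L)\neq0\qquad\text{for all large } r.
\end{equation}

By \eqref{eq:stair}, we may represent $\sigma^{-2r}L$ by $L^\beta$, where $\beta$ is a staircase function with $r$ steps of height $-2\pi$. Make the steps rescaled copies of one another, and place them so far out that $K=L'[mI(\gamma)]$ there. Each step shifts the grading by $-2d$.

The complex $CF(K,L^\beta)$ has two kinds of generators. The first are the points of $K\cap L$, made transverse by a compactly supported perturbation of $K$. Their degrees do not depend on $r$. The second lie in the steps. By Lemma~\ref{lem:shell}, their degrees are
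$$\delta+mI(\gamma)+2ad,\qquad0\leq a<r,$$
where $\delta$ lies in a finite set independent of $m$ and $r$.

For large $r$, \eqref{eq:nonzero} requires a generator of the second kind to have degree $(b+2r)d$. Dividing by $d$ gives
$$b=\frac{\delta+mI(\gamma)}{d}+2(a-r)\leq\frac{mI(\gamma)}{d}+C,$$
with $C$ independent of $m$. Since $b=m\mu(\gamma)+O(1)$, we conclude that $\mu(\gamma)\leq I(\gamma)/d$. The same inequality for $\gamma^{-1}$ gives equality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
By Proposition~\ref{prop:loops}, $\mu_j-\mu_k$ vanishes on $\pi_1(\cG)$. This subgroup is central, so $\mu_j-\mu_k$ is constant on its cosets and descends to $\cG$.

Let $\Psi_*(t)\in\cG$ be the projection of $\Psi(t_1,\dots,t_{k-1},0)$. On every lift of $\Psi_*(t)$ we have $\mu_j-\mu_k=t_j$. This proves linear independence. By Proposition~\ref{prop:nu}(3) it also gives $\nu_*(\Psi_*(t))\geq c\|t\|_\infty$ for some $c>0$. The upper bound follows from part (1).
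\end{proof}

\subsection{Examples}

\begin{exm}
Let $V'$ be the connected boundary of a Liouville domain $W'$. Join $k$ copies of $D$ to $W'$ by $1$-handles, attached at points outside the sets $P_j$. The result has $k$ free spheres, and its boundary is
$$V'\,\#\,ST^*S^n\,\#\cdots\#\,ST^*S^n.$$
Theorem~\ref{thm:main}(1) always applies, and part (2) applies if $2c_1(W')=0$.

For $n=k=2$ and $W'=\emptyset$ we obtain a non-zero homogeneous quasi-morphism on $\cG(\R P^3\#\R P^3)$. In particular, the commutator length on this group is unbounded.
\end{exm}

\begin{exm}\label{exm:noloop}
Take $W'$ to be the unit codisc bundle of $\T^n$, with all the $1$-handles attached over a small closed ball $B\subset\T^n$. We claim that the resulting manifold $V$ has no positive loop. In particular it has no periodic Reeb flow. The proof is a growth argument in the spirit of \cite{FLS}.

\begin{proof}
Use a grading that is the standard one on $T^*\T^n$. Suppose $\gamma$ is a positive loop. It is dominant, so $\mu_1(\gamma)>0$. Hence $I(\gamma)\neq0$ by Proposition~\ref{prop:loops}.

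Let $F,F'$ be the cotangent fibers over distinct points $q,q'\notin B$. Choose $\bar\gamma$ supported in a shell. Then $\gamma^mF$ is obtained by repeating one modification $m$ times, with $u=I(\gamma)\neq0$. By Lemma~\ref{lem:shell}, the number of generators in any fixed degree is bounded independently of $m$. So $\dim HF^0(\gamma^mF,F')$ is bounded.

On the other hand, $\pi_1(W)=\Z^n$. Fix a lift $\widetilde F$ of $F$ to the universal cover. The space $HF(\gamma^mF,F')$ splits as a direct sum indexed by the infinitely many lifts $\widetilde F'$ of $F'$.

Given such a lift, push $q$ to $q'$ along a path in $\T^n\setminus B$ in the corresponding homotopy class. The cotangent lift of this isotopy defines $h\in\tcG$ with $h\widetilde F=\widetilde F'$, preserving the standard gradings. For all large $m$ we have $\gamma^mh^{-1}\succ\id$. The continuation element of this isotopy lies in the summand of $HF^0(\gamma^mF,F')$ indexed by $\widetilde F'$. It is non-zero by (F3), because $HF(\T^n,F')\neq0$. Hence $\dim HF^0(\gamma^mF,F')\to\infty$, a contradiction.
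\end{proof}
\end{exm}

\begin{exm}
Let $n\geq4$ be even. We claim that $S^{2n-1}$ bounds a Weinstein domain with $k$ free spheres and $c_1=0$, for every $k$. Both parts of Theorem~\ref{thm:main} then apply. By contrast, all conjugation-invariant norms are bounded for the standard sphere \cite{FPR}.

\begin{proof}
The complement $X$ of an open ball in $S^n\times S^n$ is obtained from a neighborhood $D$ of the diagonal by attaching one $n$-handle along a fiber $\Lambda$ of $\partial D$. The almost complex structure of $D$ extends to $X\simeq S^n\vee S^n$, since $TX$ is trivial over the second sphere.

We may assume that $\Lambda$ is the fiber defining $P$. The normal bundle of $P$ in $\partial D$ restricts to $\Lambda$ as $T^*S^{n-1}$. This bundle has a nowhere vanishing section, since $n-1$ is odd. So $\Lambda$ can be pushed off $P$.

Eliashberg's theorem (\cite{E90}, \cite[Chapter 7]{CE}) says that for $n>2$, a handle over which the almost complex structure extends can be realized as a Weinstein handle after a $C^0$-small isotopy of its attaching sphere. Thus $X$ is a Weinstein domain with one free sphere. A boundary connected sum of $k$ copies has boundary $S^{2n-1}$ and $H^2=0$.
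\end{proof}
\end{exm}

\section{Obstructions}\label{sec:obstr}

\subsection{Overview}

Every cosphere bundle is orderable \cite{CN}, so it carries the norm $\nu$. The following result shows that this norm can be bounded.

\begin{thm}\label{thm:bounded}
Let $M=M_1\times M_2$ be a product of closed connected manifolds of positive dimension, and let $V=ST^*M$. Then, for any contact form,
$$\nu\leq3(\dim M+2)\quad\text{on }\tcG(V).$$
Consequently, every monotone conjugation-invariant norm on $\tcG(V)$ is bounded, and every monotone homogeneous quasi-morphism vanishes.
\end{thm}

The second sentence follows from the first by Proposition~\ref{prop:nu}. It applies in particular to the oscillation norm of \cite{CS}.

We identify $SV$ with the complement of the zero section in $T^*M$. Fix a product metric on $M$, scaled so that $|p|\leq s$. Any Hamiltonian that is at most $|p|$ then generates an element $\preceq e$. Isotopies of $M_2$ act on $M$, and hence define elements of $\tcG(V)$.

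\subsection{A shortening lemma}

\begin{lemma}\label{lem:short}
Let $Q$ be a compact subset of a chart $U\cong\R^l$ of $M_2$. If $g\in\tcG$ is generated by a Hamiltonian supported over $M_1\times Q$, then $\nu_+(g)\leq3$.
\end{lemma}

\begin{proof}
Choose coordinates $y$ on $U$ so that $Q$ lies in the cube $C=(-1,1)^l$. Let $0\leq\rho\leq1$ be supported in $C$ and equal to $1$ on $Q$. For some $A>0$ we have $g\preceq h^1$, where $h^t$ is the flow of $A\rho(y)|p|$. It suffices to bound $\nu_+(h^1)$.

Let $m$ be a large integer. Let $\kappa$ be an isotopy supported in $U$ whose end is $y\mapsto y/m^2$ on $C$. Fix a vector field $v$, compactly supported in $U$ and equal to $\partial/\partial y_1$ on $(-2,2)^l$. Let $\theta$ be its flow for time $2/m^2$. The cubes $\theta^j\kappa(C)$, $0\leq j<m$, are disjoint. On $M_1\times C$ the differentials of the maps $\theta^j\kappa$ are bounded by a constant $B$ independent of $j$ and $m$.

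Put $u_j=\theta^j\kappa\,h^{1/m}\,(\theta^j\kappa)^{-1}$. The Hamiltonian of $u_j$ is supported over $M_1\times\theta^j\kappa(C)$ and is at most $AB|p|/m$. Therefore the $u_j$ commute in $\tcG$, and
$$w=u_0u_1\cdots u_{m-1}\preceq e$$
once $m\geq AB$. The Hamiltonians of $\theta^{\pm1}$ are $\pm2p(v)/m^2$, so also $\theta^{\pm1}\preceq e$ for large $m$.

Let $b=\prod_{j=0}^{m-2}u_j^{m-1-j}$. Then $\theta b\theta^{-1}=\prod_{j=1}^{m-1}u_j^{m-j}$, and hence $b\,\theta b^{-1}\theta^{-1}=u_0^mw^{-1}$. It follows that
$$\kappa h^1\kappa^{-1}=u_0^m=(b\theta b^{-1})\,\theta^{-1}\,w\preceq(beb^{-1})\,e\,e.\qedhere$$
\end{proof}

\subsection{Boundedness}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Let $f\in\tcG$ be generated by a Hamiltonian that is at most $T|p|$, where $T>0$. Write $(q_i,p_i)$ for points of $T^*M_i$. For $\delta>0$ put
$$H=T\sqrt{|p_1|^2+\delta^2|p_2|^2},\qquad H'=T\sqrt{\delta^2|p_1|^2+|p_2|^2}.$$
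These are smooth contact Hamiltonians. They Poisson commute, and $H+H'\geq T|p|$. So $f\preceq hh'$, where $h$ and $h'$ are the elements they generate. We show that $\nu_+(h)\leq3(\dim M_2+1)$ for all small $\delta$. By symmetry $\nu_+(h')\leq3(\dim M_1+1)$, and the theorem follows.

A closed connected $l$-manifold is covered by $l+1$ charts diffeomorphic to $\R^l$. Take such a cover $U_1,\dots,U_N$ of $M_2$, with $N=\dim M_2+1$, and a subordinate partition of unity $\chi_1,\dots,\chi_N$. Choose $\delta$ so small that the closed $T\delta$-neighborhood $Q_j$ of $\operatorname{supp}\chi_j$ lies in $U_j$ for every $j$.

Let $h_j^t$ be the flow of $(\chi_1+\dots+\chi_j)(q_2)\cdot H$. Thus $h_0^t=\id$ and $h_N^1=h$. The cut-off does not depend on $p$, so along each of these flows
$$|\dot q_2|\leq\Bigl|\frac{\partial H}{\partial p_2}\Bigr|\leq T\delta.$$
The path $(h_{j-1}^t)^{-1}h_j^t$, $t\in[0,1]$, is generated by $(\chi_jH)\circ h_{j-1}^t$. By the estimate above, this Hamiltonian is supported over $M_1\times Q_j$. Lemma~\ref{lem:short} gives $\nu_+\bigl((h_{j-1}^1)^{-1}h_j^1\bigr)\leq3$. The product of these $N$ elements is $h$, so $\nu_+(h)\leq3N$.
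\end{proof}

\begin{rem}
Contact isotopies lift to finite covers, and the lift preserves $\preceq$ and Reeb flows. Every element is dominated by some $e^T$, so the bound of Theorem~\ref{thm:bounded} holds for all finite covers of $V$, with the lifted contact form. By Kanda's classification \cite{Ka}, it therefore holds for every tight contact structure on $\T^3$.
\end{rem}

Theorems~\ref{thm:main} and~\ref{thm:bounded}, together with Example~\ref{exm:noloop}, show that orderability is not sufficient for the existence of an unbounded monotone norm, and that a positive loop is not necessary. They do not characterize the manifolds for which $\nu$ is unbounded. Our boundedness proof also uses monotonicity in an essential way, which leaves the following question.

\begin{question}
Is the contact fragmentation norm on $\tcG(\T^3)$ bounded? More generally, if $V$ is closed and orderable, is the fragmentation norm bounded by a multiple of $\nu$?
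\end{question}

\end{document}
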